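\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Tay}{Tay}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\frd}{{\mathfrak d}}
\newcommand{\bbA}{{\mathbb A}}
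\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\tG}{{\widetilde\Gamma}}

\title{On the least degree of a point on a random complete intersection over a global function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complete intersections of fixed multidegree $(d_1,\dots,d_r)$ in $\bbP^n$ over a global function field, ordered by height. We show that 100\% of them acquire no point over any separable extension of degree at most $c\,d_1\cdots d_r$, where $c>0$ depends only on $n$. This is optimal up to the value of $c$, and it holds for every constant field. The proof also shows that, in any characteristic, every curve on a general complete intersection has gonality greater than $c\,d_1\cdots d_r$.
\end{abstract}

\tableofcontents

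\section{Introduction}\label{sec_intro}

Let $X\subset\bbP^n$ be a smooth complete intersection of multidegree $(d_1,\dots,d_r)$ over a global field $K$. A general linear section produces a point of $X$ over a separable extension of degree at most $d_1\cdots d_r$. It is natural to ask whether a typical $X$ has points of much smaller degree.

For rational points on hypersurfaces of degree $d$ over $\bbQ$, Poonen and Voloch \cite{PV} conjectured that the soluble equations have density zero when $d>n+1$. The opposite range $d\le n$ is the subject of \cite{BLS}. For hyperelliptic curves, averages of Selmer groups show that rational points are absent with a probability which tends to 1 with the genus \cite{Bha}, and that points of odd degree are absent with positive probability \cite{BGW}. Diophantine methods give finiteness or non-density statements for individual varieties, as in \cite{DK, GR}, but these leave room for sporadic points.

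The corresponding geometric question has received much attention. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite[Problem 4.1]{BDELU} asked whether the measures of irrationality of a very general complex complete intersection grow like the product of the degrees. After partial results, among them \cite{Chen}, this was proved by Chen, Church and Zhao \cite{CCZ}.

In this paper we establish the arithmetic form of this multiplicative law over global function fields. With probability one, the least degree of a separable point has the order of magnitude $d_1\cdots d_r$.

The family is defined as follows. Let $K=\bbF_q(B)$, where $B$ is a smooth, projective, geometrically connected curve. Fix integers $1\le r<n$ and $1\le d_1\le\dots\le d_r$. For a line bundle $\cL$ on $B$, let $\cF_\cL$ be the finite set of tuples $f=(f_1,\dots,f_r)$, where $f_i$ is a form of degree $d_i$ in $x_0,\dots,x_n$ with coefficients in $H^0(B,\cL)$. Each such tuple defines a closed subscheme $X_f\subset\bbP^n_K$. Let $\mu(X_f)$ be the least degree of a finite separable extension $K'/K$ with $X_f(K')\ne\emptyset$.

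\begin{theorem}\label{thm_intro_1}
For each $n\ge2$ there is a constant $c>0$, depending only on $n$, such that for every global function field $K$ and every multidegree we have
\[ \frac{|\{f\in\cF_\cL \mid \mu(X_f)\le c\,d_1\cdots d_r\}|}{|\cF_\cL|}=O\big(q^{-c\deg\cL}\big) \]
as $\deg\cL\to\infty$. The implied constant depends on $K$, $n$ and the multidegree.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Almost every $X_f$ is a smooth complete intersection (by Lemma \ref{lem_taylor}). Thus $c\,d_1\cdots d_r<\mu(X_f)\le d_1\cdots d_r$ for 100\% of the family.
\item The field and the multidegree are fixed, and only the height tends to infinity. There is no hypothesis on $q$, on the characteristic, or on the relative sizes of the $d_i$.
\item For $r=1$ and $d_1\ge 1/c$, the statement about extensions of degree 1 is the function field analogue of the conjecture of Poonen and Voloch. We know of no earlier density one result that reaches points of degree proportional to $\deg X_f$.
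\end{enumerate}
\end{remark}

The proof is intertwined with that of a geometric statement.

\begin{theorem}\label{thm_intro_2}
For each $n\ge 2$ there is a constant $c>0$, depending only on $n$, with the following property. Over any algebraically closed field, and for $f$ in a non-empty Zariski open set of tuples of multidegree $(d_1,\dots,d_r)$, the normalization of every integral curve in $X_f$ has gonality greater than $c\,d_1\cdots d_r$.
\end{theorem}

Over $\bbC$, the results and methods of \cite{CCZ} give bounds of this kind with far better constants. We need the statement in positive characteristic, and we prove it by a different argument.

Theorem \ref{thm_intro_1} is proved by a first moment estimate, summed over the closed points $\Gamma$ of $\bbP^n_K$. Put $d=d_r$. Suppose that $\Gamma$ has degree $e\le c\,d_1\cdots d_r$ and height $m$, and that it lies on a sufficiently general $X_f$. There are three steps. First, the conjugates of $\Gamma$ impose independent conditions on forms of degree $\delta$, where $\delta$ is a small multiple of $d$. This holds although $e$ can be much larger than $d$. Second, there are only $O(q^{6n\delta m})$ points with this independence property. Third, $\Gamma$ imposes at least $c_1(dm+e\deg\cL)$ linear conditions over $\bbF_q$ on the form $f_r$, where $c_1>0$ depends only on $n$. The third step is the main one. It contains a bound for the height of $\Gamma$, but such a bound alone would not make the sum over $\Gamma$ small.

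We use several known ideas. The positivity needed in the third step comes from Wronskians on hypersurfaces of Fermat type. This is the method of Brotbek \cite{Bro}, which we adapt to arbitrary characteristic and to jets along the base curve. The use of such jets in Diophantine problems follows Buium \cite{Bui}. Our lower bound for Hilbert functions is a multigraded version of an estimate of Chardin and Philippon \cite{CP}. The device of following base loci through a sequence of degrees comes from the zero estimates of transcendence theory \cite{Phi}.

The result has three limitations. The constant $c$ is very small, and we do not determine the exact value of $\mu(X_f)$. We do not treat inseparable extensions. Finally, since we differentiate the coefficients of $f_r$, the proof does not apply to number fields.

The paper is arranged as follows. In \S\ref{sec_points} we bound the genus and the number of closed points with the independence property. In \S\ref{sec_jets} we prove an ampleness theorem for jets on a general hypersurface. In \S\ref{sec_hilbert} we collect estimates for Hilbert functions, and use them to prove the independence property together with Theorem \ref{thm_intro_2}. In \S\ref{sec_counting} we estimate the number of conditions imposed by a point, and deduce Theorem \ref{thm_intro_1}.

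\subsection{Notation}

We fix $n\ge2$, and write $S_d$ for the space of forms of degree $d$ in $x_0,\dots,x_n$ over the field under discussion. The letter $k$ denotes an algebraic closure of the prime field. The genus of $B$ is $g$. Degrees and intersection numbers on $\bbF_q$-schemes are taken over $\bbF_q$, even when the scheme is not geometrically connected.

On a product of projective spaces we identify a multidegree $D$ with the corresponding divisor class, and we compare multidegrees entry by entry. For a closed subscheme $V$, let $I_V(D)$ be the space of forms of multidegree $D$ which vanish on $V$, and let $\HF_V(D)$ be its codimension in the space of all such forms. This number is unchanged by extension of the ground field. Closed subsets carry their reduced structure.

\section{Closed points of projective space}\label{sec_points}

Let $\Gamma$ be a closed point of $\bbP^n$ over a field $K$, of degree $e=[K(\Gamma):K]$. We call $\Gamma$ \emph{separable} if $K(\Gamma)/K$ is separable, and \emph{$\delta$-independent} if $\HF_\Gamma(\delta)=e$. A $\delta$-independent point is $\delta'$-independent for all $\delta'\ge\delta$.

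Suppose that $K$ is the function field of a smooth, projective, geometrically connected curve $B$ of genus $g$ over a perfect field. Let $C$ be the smooth projective curve with function field $K(\Gamma)$. It comes with morphisms $\pi:C\to B$ and $P:C\to\bbP^n$. We define the \emph{height} of $\Gamma$ to be $m=\deg P^*\cO(1)$.

\begin{lemma}\label{lem_genus}
If $\Gamma$ is $\delta$-independent, then $\deg\omega_C\le2\delta m+2e(g-1)$.
\end{lemma}

\begin{proof}
The monomials of degree $\delta$ generate the generic fibre of the rank $e$ vector bundle $\pi_*P^*\cO(\delta)$. This bundle therefore has non-negative degree. By Riemann--Roch,
\[ \delta m+\chi(\cO_C)=\chi(\pi_*P^*\cO(\delta))\ge e(1-g), \]
and $\deg\omega_C=-2\chi(\cO_C)$.
\end{proof}

\begin{lemma}\label{lem_count}
Let $K=\bbF_q(B)$ and $\delta\ge1$. The number of $\delta$-independent closed points of $\bbP^n_K$ of degree $e$ and height $m$ is $O(q^{6n\delta m})$, with an implied constant depending only on $K$, $n$, $e$ and $\delta$.
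\end{lemma}

\begin{proof}
Put $\delta'=2\delta+1$ and $y=\lfloor\delta'm/e\rfloor+2g$. Fix a line bundle $\cM$ of degree $y$ on $B$; there is one because the constant field is finite. Let $\Gamma$ be one of the points to be counted, and let $V\subset\bbP^n_K$ be an integral closed subscheme of positive dimension containing $\Gamma$.

The function $\HF_V$ is strictly increasing, so $\HF_V(\delta+1)>\HF_V(\delta)\ge e$. Hence some form of degree $\delta+1$ vanishes on $\Gamma$ but not on $V$. Its multiples span a subspace of $I_\Gamma(\delta')/I_V(\delta')$ of dimension $\HF_V(\delta)\ge e$. It follows that $\HF_V(\delta')\ge2e$. Choose $2e$ monomials of degree $\delta'$ which are linearly independent on $V$, the choice depending only on $V$.

These monomials define an $\bbF_q$-linear map
\[ H^0(B,\cM)^{2e}\to H^0(C,\pi^*\cM\otimes P^*\cO(\delta')). \]
The source has dimension at least $2e(y+1-g)$. The target has dimension at most $ey+\delta'm+e$, which is smaller. A non-zero element of the kernel is a form $G$ which vanishes on $\Gamma$ but not on $V$. Given $V$, there are at most $q^{2e(y+1)}\le q^{2\delta'm+2e(2g+1)}$ possibilities for $G$.

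Start with $V=\bbP^n_K$, and repeatedly replace $V$ by an irreducible component of $V\cap\{G=0\}$ containing $\Gamma$. At each step there are at most $(\delta')^n$ components, by B\'ezout's theorem. After $n$ steps we have $V=\Gamma$. Since $\delta'\le3\delta$, the lemma follows.
\end{proof}

\section{Jets on hypersurfaces}\label{sec_jets}

In this section we work over $k$, which may have any characteristic. We compactify a space of jets in $\bbA^1\times\bbP^n$, and find an ample class on the jets which lie on a general hypersurface.

\subsection{Preliminaries}\label{sec_prelim}

Let $\tau$ be the co-ordinate on $\bbA^1$. Put $\Pi=\Spec k[\tau]/(\tau^n)\times\bbP^n$ and $\cJ_a=k[\tau]/(\tau^n)\otimes S_a$. Consider the pairs $(x,Z)$, where $x\in\bbP^n$ and $Z\subset\Pi$ is a subscheme supported at $(0,x)$ and isomorphic to $\Spec k[z]/(z^n)$. Let $Y\subset\bbP^n\times\Hilb^n(\Pi)$ be the closure of the set of these pairs. The curvilinear subschemes of length $n$ at a given point of a smooth $(n+1)$-fold form a family of dimension $n(n-1)$, so $\dim Y=n^2$. For every $(x,Z)\in Y$, the scheme $Z$ is supported at $(0,x)$.

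Let $\cE_a$ be the rank $n$ vector bundle on $Y$ with fibres $H^0(Z,\cO(a))$. The $n$th power of the maximal ideal of $\cO_Z$ is zero, so $\cJ_a$ generates $\cE_a$ whenever $a\ge n-1$. The point $x$ and the Pl\"ucker co-ordinates of the quotient $\cJ_{n-1}\to H^0(Z,\cO(n-1))$ therefore define a morphism
\[ Y\to\bbP^n\times\bbP^M, \]
where $M$ depends only on $n$. Let $H$ and $A$ be the hyperplane classes of the two factors. Then $A$ pulls back to $\det\cE_{n-1}$.

The triples $(x,Z,f)$ with $f|_Z=0$ form a closed subset of $Y\times\cJ_d$. Its image in $\bbP^n\times\bbP^M\times\cJ_d$ is closed. We write $Y_f\subset\bbP^n\times\bbP^M$ for the fibre of this image over a point $f$ of $\cJ_d$, with values in any extension of $k$.

We will use Wronskians formed with Hasse derivatives, as in \cite{SV}. If $s_1,\dots,s_n$ are sections of a line bundle $\cM$ on a smooth curve $C$, then their Wronskian is the determinant of their principal parts of order $n-1$. It is a global section of
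\begin{equation}\label{eqn_wronskian}
\cM^{\otimes n}\otimes\omega_C^{\otimes n(n-1)/2}.
\end{equation}

\subsection{An ample class}

\begin{proposition}\label{prop_ample}
There are constants $d_0\ge1$ and $0<\lambda<1$, depending only on $n$, with the following property. For each $d\ge d_0$ there is a non-empty open subset $U_d\subset\cJ_d$ such that the $\bbQ$-divisor class $A-\lambda dH$ is ample on $Y_f$ for every point $f$ of $U_d$.
\end{proposition}

\begin{proof}
Put $\sigma=n(n+1)$ and $\lambda=1/(4n\sigma^n)$. It suffices to find one $f\in\cJ_d$ such that $A-2\lambda dH$ is nef on $Y_f$. Indeed, $A-\lambda dH$ is a positive combination of this class and the ample class $A+H$, and ampleness is an open condition in a proper family \cite[4.7.1]{EGA}.

Write $d=\epsilon+\sigma\rho$ with $n-1\le\epsilon<n-1+\sigma$. We may assume that $\rho>n$. We will take
\[ f=\sum_{|\alpha|=\sigma}a_\alpha x^{\rho\alpha},\qquad a_\alpha\in\cJ_\epsilon, \]
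where $\alpha=(\alpha_0,\dots,\alpha_n)$ is a multi-index.

We first choose the $a_\alpha$. Let $(x,Z)\in Y$, put $J=\{i\mid x_i\ne0\}$, and suppose that $|J|\ge2$. After choosing a basis of $H^0(Z,\cO(d))$, we may view
\begin{equation}\label{eqn_tuple}
\sum_{\supp\alpha\subset J}(a_\alpha x^{\rho\alpha})|_Z\;w^\alpha
\end{equation}
as an $n$-tuple of forms of degree $\sigma$ in new variables $w_i$ ($i\in J$). Call such a tuple \emph{bad} if its members are linearly dependent, or if they have infinitely many common zeros in $\bbP^{|J|-1}$.

The linearly dependent tuples have codimension at least $\sigma+2-n$. If the common zero set is infinite then, since $n\ge|J|-1$, some member vanishes on a positive-dimensional component of the zero set of its predecessors. This imposes at least $\sigma+1$ linear conditions on that member. So the bad tuples have codimension at least $\sigma+2-n>\dim Y$. For fixed $(x,Z)$, the linear map sending $(a_\alpha)$ to (\ref{eqn_tuple}) is surjective, because $\epsilon\ge n-1$ and the monomials $x^{\rho\alpha}$ which occur are invertible on $Z$. By counting dimensions, we can therefore choose the $a_\alpha$ so that (\ref{eqn_tuple}) is never bad.

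Now let $T\to Y$ be a morphism from a smooth, connected, projective curve, such that $f$ vanishes on the corresponding family $\cZ\subset T\times\Pi$. Every integral curve in $Y_f$ is the image of such a $T$, so it is enough to show that $A\cdot T\ge2\lambda d\,H\cdot T$. We may assume that $H\cdot T>0$. Let $\cH$ be the pullback of $\cO_{\bbP^n}(1)$ to $T$, and let $\xi_0,\dots,\xi_n\in H^0(T,\cH)$ be the co-ordinates of the support. Put $J=\{i\mid\xi_i\ne0\}$ and $l=|J|-1$, so that $1\le l\le n$.

Let $s_\alpha\in H^0(T,\cE_d)$ be the section defined by $a_\alpha x^{\rho\alpha}$. In a local trivialization of $\cO(1)$ we have $(x_i-\xi_i)^n=0$ on $\cZ$. Put $\rho'=\rho-n$. By the binomial theorem, $x_i^\rho$ is divisible by $\xi_i^{\rho'}$ on $\cZ$. Hence $s_\alpha=0$ unless $\supp\alpha\subset J$, and in that case
\[ s_\alpha=\xi^{\rho'\alpha}s'_\alpha,\qquad s'_\alpha\in H^0(T,\cE'),\qquad \cE'=\cE_d|_T\otimes\cH^{-\sigma\rho'}. \]
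The cycle of $\cZ$ is $n$ times the graph of the support. So Riemann--Roch gives $\deg\cE_d|_T=A\cdot T+n(d-n+1)H\cdot T$, and therefore
\begin{equation}\label{eqn_degree_E}
\deg\cE'\le A\cdot T+\sigma^2H\cdot T.
\end{equation}

Consider the section $G=\sum s'_\alpha w^\alpha$ of $\cE'\boxtimes\cO(\sigma)$ on $T\times\bbP^l$. Since $f$ vanishes on $\cZ$, this section vanishes on the graph $T'$ of the morphism $(\xi_i^{\rho'})_{i\in J}:T\to\bbP^l$. We have $\cO(1)\cdot T'=\rho'H\cdot T$. Over a general point of $T$, the section $G$ is the tuple (\ref{eqn_tuple}) with its variables rescaled. Over such a point, therefore, the $s'_\alpha$ generate $\cE'$ and $G$ has finitely many zeros.

It follows that $\cN=\det\cE'\boxtimes\cO(\sigma)$ is nef, and that $T'$ is an irreducible component of the common zero set of the sections
\[ s'_{\alpha^{(1)}}\wedge\dots\wedge s'_{\alpha^{(n-1)}}\wedge G\in H^0(T\times\bbP^l,\cN). \]
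Starting from $T\times\bbP^l$, cut by one of these sections which does not vanish identically, pass to a component containing $T'$, and repeat. After $l$ steps we arrive at $T'$. Since $\cN$ and $\cO(1)$ are nef, we obtain
\[ \rho'H\cdot T\le\cN^l\cdot\cO(1)=l\sigma^{l-1}\deg\cE'\le n\sigma^{n-1}(A\cdot T+\sigma^2H\cdot T), \]
using (\ref{eqn_degree_E}). As $\rho'\ge d/\sigma-n-2$, this gives $A\cdot T\ge2\lambda d\,H\cdot T$ once $d$ is large in terms of $n$.
\end{proof}

Let $U_d^0\subset S_d$ be the image of $U_d$ under reduction modulo $\tau$. It is open and non-empty.

\begin{corollary}\label{cor_curves}
Let $k'/k$ be algebraically closed, let $d\ge d_0$, and let $f\in U^0_d(k')$. Let $C$ be the normalization of an integral curve of degree $m$ in the hypersurface $f=0$. Then
\[ \lambda dm\le n(n-1)\big(m+\tfrac12\deg\omega_C\big). \]
\end{corollary}

\begin{proof}
Lift $f$ to $\tilde f\in U_d(k')$. The map $C\to\{0\}\times\bbP^n$ is unramified at a general point $z$. Sending $z$ to the image of the divisor $nz$ defines a rational map $C\to Y$, and hence a morphism $C\to Y_{\tilde f}$. Its non-zero Pl\"ucker co-ordinates are Wronskians of monomials of degree $n-1$ in $x_0,\dots,x_n$. By (\ref{eqn_wronskian}), $A\cdot C$ is at most the right-hand side of the stated inequality. By Proposition \ref{prop_ample}, it is at least the left-hand side.
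\end{proof}

\section{Interlude on Hilbert functions and gonality}\label{sec_hilbert}

We begin with two general estimates. In both, the ground field is algebraically closed, $\bbP$ is a product of projective spaces of total dimension $N$, and $D$ is a multidegree with positive entries.

\begin{lemma}\label{lem_upper}
Let $V\subset\bbP$ be a closed subset.
\begin{enumerate}
\item For each integer $a\ge1$, we have $\HF_V(aD)\le(2a^2)^N\HF_V(D)$.
\item If $V$ has pure dimension $j$, then $\HF_V(D)\le(j+1)\,D^j\cdot V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by general linear forms shows that $\HF_V$ is non-decreasing in each entry. Fix a monomial order. Then $\HF_V$ counts the monomials outside the initial ideal of $V$, and this set of monomials is closed under taking divisors. There are at most $2N$ variables, so the map $x^\alpha\mapsto x^{\lfloor\alpha/a\rfloor}$ has fibres of size at most $a^{2N}$. It sends the monomials of multidegree $aD$ into at most $2^N$ multidegrees, all of them at most $D$. This proves the first part.

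For the second part we may assume that $V$ is irreducible. Embed it by $D$. An irreducible variety of dimension $j$ and degree $\Delta$ spans a projective space of dimension at most $\Delta+j-1$. Hence $\HF_V(D)\le D^j\cdot V+j$.
\end{proof}

We say that a closed subset $V\subset\bbP$ has \emph{level} $D$ if it is a union of irreducible components of the common zero set of some forms of multidegree $D$. It then has level $D'$ for every $D'\ge D$. The proof of the next lemma uses the B\'ezoutian, as in \cite{SS}.

\begin{lemma}\label{lem_lower}
If $V$ has pure dimension $j$ and level $D$, then $\HF_V(ND)\ge D^j\cdot V$.
\end{lemma}

\begin{proof}
Take $N-j$ general linear combinations of the given forms. The components of $V$ are still components of their common zero set. Now take $j$ general forms of multidegree $D$. They cut $V$ in a set $\Sigma$ of $D^j\cdot V$ distinct points, none of which lies on any other component. In a suitable affine chart $\bbA^N$, the points of $\Sigma$ are thus isolated common zeros of $N$ polynomials $g_1,\dots,g_N$ of multidegree at most $D$. Let $Q$ be the product of the local rings at the points of $\Sigma$ of the scheme $g_1=\dots=g_N=0$. It suffices to show that $Q$ is spanned by polynomials of multidegree at most $ND$.

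Using divided differences, write $g_i(x)-g_i(y)=\sum_l a_{il}(x,y)(x_l-y_l)$, and put $\Delta=\det(a_{il})$. Then $\Delta$ has multidegree at most $ND$ in $x$. By Cramer's rule, $(x_l-y_l)\Delta=0$ in $Q\otimes Q$ for each $l$. Consequently the map
\[ \Phi:Q^\vee\to Q,\qquad\psi\mapsto(1\otimes\psi)(\Delta), \]
is $Q$-linear.

The socle of $Q^\vee$ is spanned by the evaluation maps at the points $z\in\Sigma$. Their images under $\Phi$ are the elements $\Delta(x,z)$. Now $\Delta(x,z)$ is the determinant of a matrix which expresses the regular sequence $(g_i)$ at $z$ in terms of the regular parameters $(x_l-z_l)$. Such a determinant generates the socle of the local factor of $Q$ at $z$, by \cite[Corollary 2.3.10]{BH}. It is zero in the other factors, being annihilated by each $x_l-z_l$. So $\Phi$ is injective on the socle, hence injective, hence bijective. Its image is spanned by polynomials of multidegree at most $ND$.
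\end{proof}

We now apply these estimates to finite subsets of complete intersections. For the rest of this section, $k'$ denotes an arbitrary algebraically closed extension of $k$.

\begin{lemma}\label{lem_generic}
There is a non-empty open subset $\Omega'\subset S_{d_1}\times\dots\times S_{d_r}$, defined over $k$, with the following property. If $f\in\Omega'(k')$, then there do not exist a set $\Gamma\subset X_f(k')$ of at most $d_1\cdots d_r$ points and integers $j\ge0$ and $1\le\delta\le\delta'$ such that:
\begin{enumerate}
\item the zero set of $I_\Gamma(\delta)$ has dimension at most $j$ at each point of $\Gamma$;
\item $n\HF_\Gamma(\delta)<\HF_\Gamma(\delta')$;
\item at least $j+1$ of the degrees $d_i$ are greater than or equal to $\delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tuples $f$ for which such data exist form a constructible set, by Chevalley's theorem. It is enough to show that this set does not contain the generic point. We therefore suppose that the data exist, and show that the coefficients of $f$ are algebraically dependent over $k$.

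Choose $\HF_\Gamma(\delta)$ monomials which span a complement to $I_\Gamma(\delta)$, and let $\operatorname{pr}:S_\delta(k')\to I_\Gamma(\delta)$ be the projection along this complement. The zero set of $n$ general elements of $I_\Gamma(\delta)$ is the union of the zero set of $I_\Gamma(\delta)$ and a finite set. Since $S_\delta(k)^n$ is Zariski dense in $S_\delta(k')^n$, we can take these elements to be $\operatorname{pr}(G_1),\dots,\operatorname{pr}(G_n)$ with $G_i\in S_\delta(k)$. Their coefficients generate a field $k_1$ of transcendence degree at most $n\HF_\Gamma(\delta)$ over $k$. By the first condition, each point of $\Gamma$ generates an extension of $k_1$ of transcendence degree at most $j$.

Put $e'=\HF_\Gamma(\delta')$, and choose $e'$ points of $\Gamma$ which impose independent conditions on forms of degree $\delta'$. They are defined over a field $k_2$ of transcendence degree at most $n\HF_\Gamma(\delta)+je'<(j+1)e'$ over $k$. By the third condition, the coefficients of $f$ satisfy $(j+1)e'$ independent linear equations over $k_2$. So they are algebraically dependent over $k$.
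\end{proof}

The next proposition contains Theorem \ref{thm_intro_2}.

\begin{proposition}\label{prop_independence}
Let $0<\eta<\lambda/n^2$. There is a constant $c>0$, depending only on $n$ and $\eta$, with the following property. For each multidegree $d_1\le\dots\le d_r$ with $1\le r<n$, there is a non-empty open subset $\Omega\subset S_{d_1}\times\dots\times S_{d_r}$, defined over $k$, such that for all $f\in\Omega(k')$:
\begin{enumerate}
\item If $K\subset k'$ is a subfield, and $\Gamma$ is a separable closed point of $\bbP^n_K$ of degree $e\le c\,d_1\cdots d_r$ whose geometric points lie on $X_f$, then $\Gamma$ is $\lfloor\eta d_r\rfloor$-independent.
\item The normalization of every integral curve in $X_f$ has gonality greater than $c\,d_1\cdots d_r$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $r$. The gonality of a curve is at most its degree, and a variety of positive dimension contains a curve of no larger degree. By the second part for smaller values of $r$, we may therefore assume the following for some $c'=c'(n,\eta)\in(0,1)$:
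\begin{itemize}
\item[$(*)$] For $0\le s<r$, each positive-dimensional subvariety of $\{f_1=\dots=f_s=0\}$ has degree at least $c'd_1\cdots d_s$.
\end{itemize}
For $s=0$ this is trivial.

Put $d=d_r$, $\Lambda=n^2(n+2)$ and $\theta=\eta/(2\Lambda^{n+1})$. Choose $c<\theta^nc'$ so small that $c^{-1/n}\ge\max(d_0,\Lambda^{n+1}/\eta)$. If $c\,d_1\cdots d_r<1$ then there is nothing to prove. So we may assume that $d\ge d_0$ and $\eta d\ge\Lambda^{n+1}$. We choose $\Omega\subset\Omega'$ so that $(*)$ holds and $f_r\in U_d^0$.

For the first part, we identify $\Gamma$ with its set of $e$ geometric points. For $0\le i\le n+1$ put
\[ \delta_i=\Lambda^i\lfloor\eta d/\Lambda^{n+1}\rfloor, \]
so that $\theta d\le\delta_i\le\eta d$. Let $Z_i$ be the zero set of $I_\Gamma(\delta_i)$. It is defined over $K$, so it has the same dimension $j_i$ at all points of $\Gamma$. We have $n\ge j_0\ge\dots\ge j_{n+1}\ge0$. Fix $i$ with $j_i=j_{i+1}$, and call this common value $j$.

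Let $V$ be the union of the $j$-dimensional components of $Z_{i+1}$ which meet $\Gamma$. Each of them is also a component of $Z_i$. Thus $V$ has level $\delta_i$, and hence level $\delta_{i+1}/n$. Since $\Gamma\subset V\subset Z_{i+1}$, Lemma \ref{lem_lower} gives
\begin{equation}\label{eqn_stable}
e\ge\HF_\Gamma(\delta_{i+1})=\HF_V(\delta_{i+1})\ge(\delta_{i+1}/n)^j\deg V.
\end{equation}
If $j=0$ then $V=\Gamma$ and $\deg V=e$, and the first part follows.

Suppose that $j\ge1$. Let $s$ be the number of degrees $d_l$ which are at most $\delta_{i+1}$. Then $s<r$, and $f_1,\dots,f_s$ vanish on $Z_{i+1}$. If $j\ge r-s$, then (\ref{eqn_stable}) and $(*)$ give
\[ e\ge(\theta d)^{r-s}c'd_1\cdots d_s>c\,d_1\cdots d_r, \]
contrary to hypothesis. So $r-s\ge j+1$. Moreover, Lemma \ref{lem_upper} and (\ref{eqn_stable}) give
\[ n\HF_\Gamma(\delta_i)\le n(n+1)\delta_i^j\deg V<(\delta_{i+1}/n)^j\deg V\le\HF_\Gamma(\delta_{i+1}). \]
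The three conditions of Lemma \ref{lem_generic} now hold with $\delta=\delta_i$ and $\delta'=\delta_{i+1}$. This contradiction proves the first part.

For the second part, let $C$ be the normalization of an integral curve of degree $m$ in $X_f$. Let $t\in k'(C)$ be a non-constant function of least degree $e$, and suppose that $e\le c\,d_1\cdots d_r$. In characteristic $p$, minimality shows that $t$ is not a $p$th power. So in all cases $k'(C)/k'(t)$ is separable. The generic point of $C$ thus defines a separable closed point of $\bbP^n_{k'(t)}$, of degree $e$ and height $m$, which lies on $X_f$.

By the first part, applied over an algebraic closure of $k'(t)$, this point is $\delta$-independent for $\delta=\lfloor\eta d\rfloor\ge n$. Lemma \ref{lem_genus} with $g=0$ gives $\deg\omega_C\le2\delta m$. Corollary \ref{cor_curves} then gives
\[ \lambda d\le n(n-1)(1+\delta)\le n^2\delta\le n^2\eta d, \]
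which contradicts the choice of $\eta$.
\end{proof}

\section{Counting complete intersections}\label{sec_counting}

We now return to the global field $K=\bbF_q(B)$, and put $h=\deg\cL$. We assume throughout that $h$ is large in terms of $K$ and $n$. In particular, we can write $\cL=\cO_B(\frd)$ with $\frd$ effective, and regard $H^0(B,\cL)$ as a subspace of $K$.

\subsection{Jets of equations and of points}\label{sec_lift}

Fix $t\in K$ such that $K/\bbF_q(t)$ is finite and separable. For each finite separable extension $K'/K$, there is a unique $\bbF_q$-algebra homomorphism
\[ \Tay:K'\to K'[\tau]/(\tau^n) \]
which lifts the identity and sends $t$ to $t+\tau$. Its coefficients are the Hasse derivatives with respect to $t$. We apply it to forms coefficient by coefficient.

Call a place $v$ of $K$ \emph{good} if $t$ is regular at $v$ and $dt$ does not vanish there. At a good place the Hasse derivatives preserve the local ring $\cO_v$, and the $i$th derivative lowers valuations by at most $i$. At each of the finitely many other places, the derivatives of order less than $n$ lower valuations by a bounded amount. So there is a divisor $\frd_0$, independent of $\cL$, such that
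\begin{equation}\label{eqn_poles}
\Tay H^0(B,\cL)\subset H^0(B,\cO_B(n\frd+\frd_0))[\tau]/(\tau^n).
\end{equation}

\begin{lemma}\label{lem_taylor}
Let $\Theta$ be a non-zero polynomial over $\bbF_q$ in $nl$ variables. Choose $a_1,\dots,a_l\in H^0(B,\cL)$ uniformly and independently. Then the probability that $\Theta$ vanishes at the coefficients of $\Tay a_1,\dots,\Tay a_l$ is $O(q^{-h/n})$.
\end{lemma}

\begin{proof}
The number of places of degree $\lfloor(h-2g+1)/n\rfloor$ grows exponentially with $h$. So for large $h$ there is a good place $v$ of this degree outside the support of $\frd$. Let $\varpi$ be a uniformizer at $v$, and let $\bbF_v$ be the residue field. By Riemann--Roch, $H^0(B,\cL)$ surjects onto $\cO_v/(\varpi^n)$. The map $\Tay$ induces an isomorphism $\cO_v/(\varpi^n)\cong\bbF_v[\tau]/(\tau^n)$, since it sends $\varpi$ to a generator of the maximal ideal. Hence the $nl$ coefficients are uniformly distributed modulo $v$. The Schwartz--Zippel inequality bounds the probability by $\deg\Theta/|\bbF_v|$.
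\end{proof}

Fix a birational morphism from $B$ onto a plane curve $B_0\subset\bbP^2$. Put
\[ \bbP=\bbP^2\times\bbP^n\times\bbP^M,\qquad N=2+n+M. \]
Let $F$ be the class of $\cO_{\bbP^2}(u)$, where $u=\lfloor(h-g)/\deg B_0\rfloor$, and let $\phi=u\deg B_0$ be its degree on $B$. Then $\phi=h-O(1)$, and we may assume that $\phi\ge h/2$ and $u\ge\deg B_0$. The line bundle $\cL\otimes F^{-1}$ on $B$ has degree at least $g$, so it has a non-zero section.

Let $\Gamma$ be a separable closed point of $\bbP^n_K$ of degree $e$ and height $m$, with associated curve $C$. After permuting the co-ordinates, we can write it as $(1:u_1:\dots:u_n)$ with $u_i\in K(\Gamma)$. The graph of $(1:\Tay u_1:\dots:\Tay u_n)$ is a curvilinear subscheme of $\Pi$ of length $n$, defined over $K(\Gamma)$. Its Pl\"ucker co-ordinates define a morphism $C\to\bbP^M$. Together with $\pi$ and $P$, this gives a morphism $C\to\bbP$ over $\bbF_q$. Let $\tG\subset\bbP$ be its image. The map $C\to\bbP^2\times\bbP^n$ is already birational onto its image, and we have
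\[ F\cdot\tG=e\phi,\qquad H\cdot\tG=m. \]

\begin{lemma}\label{lem_lift}
Suppose that $\Gamma$ is $\delta$-independent, where $\delta\ge1$, and that $f\in H^0(B,\cL)\otimes S_d$ vanishes on $\Gamma$.
\begin{enumerate}
\item We have $A\cdot\tG\le2n^2\delta m+O(e)$, with an implied constant depending only on $K$ and $n$.
\item There is an integer $a_0$, depending only on $n$, with the following property. Let $V\supset\tG$ be an irreducible closed subset of the zero set of $I_\tG(a_0(F+dH+A))$. Then $V$ maps onto $B_0$, and its generic fibre $V_K$ is contained in $Y_{\Tay f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Pl\"ucker co-ordinates are the maximal minors of the matrix whose columns are the elements $\tau^a\Tay(u^\alpha)$ of $K(\Gamma)[\tau]/(\tau^n)$, where $a\le n-1$ and $u^\alpha$ is a monomial of degree at most $n-1$ in $u_1,\dots,u_n$. Since $\tau=\Tay(t)-t$, each minor is a linear combination of Wronskians of the functions $t^au^\alpha$. The coefficients are polynomials in $t$ of degree at most $n(n-1)$. By (\ref{eqn_wronskian}),
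\[ A\cdot\tG\le n(n-1)\big(m+\tfrac12\deg\omega_C+2e[K:\bbF_q(t)]\big). \]
The first part now follows from Lemma \ref{lem_genus}.

For the second part, consider all graphs $x_i/x_0=\sum_{l<n}u_{il}\tau^l$ ($1\le i\le n$). They form a copy of $\bbA^{n^2}$ in $Y$. Let $y_0$ be the Pl\"ucker co-ordinate attached to the elements $\tau^lx_0^{n-1}$ ($0\le l<n$). Let $y_{il}$ be the one obtained by replacing $\tau^lx_0^{n-1}$ with $x_0^{n-2}x_i$. On a graph we have $y_0\ne0$ and $u_{il}=\pm y_{il}/y_0$. So $\bbA^{n^2}$ embeds as a closed subset of the chart $x_0y_0\ne0$ of $\bbP^n\times\bbP^M$. Its equations are defined over the prime field, and their degrees are bounded in terms of $n$.

The condition that $\Tay f$ vanishes on the graph consists of $n$ further equations. They have degree at most $d$ in the $u_{i0}=x_i/x_0$ and degree less than $n$ in the other $u_{il}$, and they are linear in the coefficients of $\Tay f$.

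Let $\mathfrak c$ be the conductor divisor of $B\to B_0$. For large $h$, the line bundle $F^{n+1}(-n\frd-\frd_0-\mathfrak c)$ on $B$ has a non-zero section. By (\ref{eqn_poles}), multiplication by this section turns the coefficients of $\Tay f$ into sections of $F^{n+1}$ on $B_0$. These extend to $\bbP^2$, since $B_0$ is a plane curve.

Homogenize all of these equations, and adjoin the equation of $B_0$. We obtain forms which vanish on $\tG$ and have multidegree at most $a_0(F+dH+A)$, for some $a_0=a_0(n)$. They therefore vanish on $V$. Since $V$ contains $\tG$, it maps onto $B_0$ and meets the chart. A dense open subset of $V_K$ thus lies in the closed set $Y_{\Tay f}$, and hence so does $V_K$.
\end{proof}

\subsection{The conditions imposed by a point}

\begin{proposition}\label{prop_rank}
There are constants $\eta_1,c_1\in(0,1)$, depending only on $n$, with the following property. Let $d\ge d_0$ and $1\le\delta\le\eta_1d$, and let $h$ be large in terms of $K$ and $n$. Let $\Gamma$ be a $\delta$-independent separable closed point of degree $e$ and height $m$. Suppose that some $f\in H^0(B,\cL)\otimes S_d$ with $\Tay f\in U_d$ vanishes on $\Gamma$. Then the forms which vanish on $\Gamma$ make up an $\bbF_q$-subspace of $H^0(B,\cL)\otimes S_d$ of codimension at least $c_1(dm+eh)$.
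\end{proposition}

\begin{proof}
Put
\[ L=F+dH,\qquad\ell=L\cdot\tG=e\phi+dm,\qquad R=\HF_\tG(L). \]
Since $\cL\otimes F^{-1}$ has a non-zero section, the codimension in question is at least $R$. So it suffices to bound $\ell/R$ in terms of $n$. We work with closed subsets of $\bbP$ over $\bbF_q$. They are geometrically reduced, so Lemmas \ref{lem_upper} and \ref{lem_lower} apply to them.

For an integer $\beta\ge1$, put $D_\beta=\beta F+dH+A$. By a \emph{stage} we mean a triple $(a,\beta,\kappa)$, where $a\ge a_0$ and $\beta\ge1$ are integers and
\[ \HF_\tG(D_\beta)\le\kappa R. \]
Its \emph{dimension} is the largest dimension of an irreducible component of the zero set of $I_\tG(aD_\beta)$ which contains $\tG$. This lies between $1$ and $N$. The triple $(a_0,1,M+1)$ is a stage, because a form of multidegree $L+A$ is a linear combination of the $M+1$ co-ordinates on $\bbP^M$ with coefficients of multidegree $L$.

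Given a stage, put $s=Na+1$, and let $b$ be the least integer greater than $sN^N/\lambda$. We claim that if
\begin{equation}\label{eqn_hypothesis}
Nb\,A\cdot\tG\le\ell/2,
\end{equation}
then there is a constant $\kappa'$, depending only on $n$, $a$ and $\kappa$, such that one of the following holds:
\begin{itemize}
\item $\ell\le\kappa'R$; or
\item there is a stage $(Nb^N,\beta',\kappa')$ of smaller dimension.
\end{itemize}
This claim implies the proposition. Indeed, starting from $(a_0,1,M+1)$, we apply it at most $N$ times, so the values of $a$, $b$ and $\kappa$ which occur are bounded in terms of $n$. By the first part of Lemma \ref{lem_lift}, condition (\ref{eqn_hypothesis}) holds for all these values of $b$, provided that $\eta_1$ is small in terms of $n$ and $h$ is large in terms of $K$ and $n$. Since the dimension is always positive, the first alternative must eventually occur.

We now prove the claim. Let $j$ be the dimension of the stage, and let $V$ run through the $j$-dimensional components of the zero set of $I_\tG(aD_\beta)$ which contain $\tG$. By Lemma \ref{lem_lift} and Proposition \ref{prop_ample}, we have $F^2\cdot V=0$, and $A-\lambda dH$ is ample on $V_K$. Put
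\[ \nu(V)=F\cdot D_\beta^{j-1}\cdot V=\phi\,(dH+A)^{j-1}\cdot V_K. \]
The $e$ geometric points of $\tG_K$ lie on $V_K$, and they impose independent conditions on forms of multidegree $dH+A$, because $\delta\le d$. Applying Lemma \ref{lem_upper} to the reduced geometric generic fibre of $V$, we find that
\begin{equation}\label{eqn_nu}
e\phi\le N\nu(V).
\end{equation}

Call $V$ \emph{persistent} if every element of $I_\tG(NaD_\beta)$ vanishes on it. If no $V$ is persistent, then the second alternative holds with $\beta'=\beta$. So suppose that persistent components exist. For each of them, Lemmas \ref{lem_lower} and \ref{lem_upper} give
\begin{equation}\label{eqn_persistent}
D_\beta^j\cdot V\le\HF_V(NaD_\beta)=\HF_\tG(NaD_\beta)\le\kappa_1R,\qquad\kappa_1=(2N^2a^2)^N\kappa.
\end{equation}
Choose a persistent component $V^*$ for which the ratio $(D_\beta^j\cdot V)/\nu(V)$ is largest, and let $\beta'$ be the ceiling of this ratio. The ratio is at least $\beta$. Hence $\beta'\ge\beta$, and (\ref{eqn_persistent}) gives $\beta'\nu(V^*)\le2\kappa_1R$. With (\ref{eqn_nu}), this yields
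\begin{equation}\label{eqn_beta}
\beta'e\phi\le2N\kappa_1R.
\end{equation}
We also have $D_{\beta'}^j\cdot V^*=D_\beta^j\cdot V^*+j(\beta'-\beta)\nu(V^*)$. So Lemma \ref{lem_upper} gives
\[ \HF_\tG(D_{\beta'})\le\HF_{V^*}(D_{\beta'})\le(N+1)(2N+1)\kappa_1R. \]
Thus $(Nb^N,\beta',\kappa')$ is a stage, where $\kappa'=4N^2b^N\kappa_1$.

If $Nb^N\beta'e\phi\ge\ell/2$, then (\ref{eqn_beta}) gives $\ell\le\kappa'R$. We may therefore assume that
\begin{equation}\label{eqn_large}
Nb^N\beta'e\phi<\ell/2.
\end{equation}
Put $E_0=adH+bA$ and $E=E_0+b^N\beta'F$. Then $aD_\beta\le E\le b^ND_{\beta'}$. To show that the new stage has smaller dimension, it is enough to find, for each persistent $V$, an element of $I_\tG(NE)$ which does not vanish on $V$. This is a question of linear algebra, so we may look for one over $\overline\bbF_q$.

We first compare two intersection numbers. Put $z=b^N\beta'\,F\cdot E_0^{j-1}\cdot V$. Then $E^j\cdot V\ge jz$, and
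\[ E^{j-1}\cdot L\cdot V=E_0^{j-1}\cdot L\cdot V+(j-1)b^N\beta'\,F\cdot E_0^{j-2}\cdot dH\cdot V, \]
where the last term is absent if $j=1$. By the choice of $\beta'$, the first term on the right is at most
\[ b^{j-1}D_\beta^j\cdot V\le b^{j-1}\beta'\nu(V)\le z/b. \]
The class $E_0-b\lambda dH$ is nef on $V_K$, so the second term is at most $(j-1)z/(b\lambda)$. Therefore
\begin{equation}\label{eqn_ratio}
E^{j-1}\cdot L\cdot V\le\frac{E^j\cdot V}{b\lambda}.
\end{equation}

Choose general divisors $L_1,\dots,L_s\in|L|$ over $\overline\bbF_q$. By Lemma \ref{lem_upper}, inequality (\ref{eqn_ratio}) and Lemma \ref{lem_lower},
\[ \sum_{i=1}^s\HF_{V\cap L_i}(NE)\le sN^N\,E^{j-1}\cdot L\cdot V<E^j\cdot V\le\HF_V(NE). \]
So there is a form $G$ of multidegree $NE$ which vanishes on each $V\cap L_i$, but not on $V$.

The system $|L|$ maps $\tG$ birationally onto its image. The divisors $L_i$ therefore meet $\tG$ in $s\ell$ distinct points altogether, and $G$ vanishes at all of them. On the other hand, (\ref{eqn_hypothesis}) and (\ref{eqn_large}) give
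\[ NE\cdot\tG=Nadm+Nb\,A\cdot\tG+Nb^N\beta'e\phi<(Na+1)\ell=s\ell. \]
The geometric components of $\tG$ are conjugate, so on each of them $G$ has more zeros than its degree allows. Hence $G$ vanishes on $\tG$. This proves the claim, and with it the proposition.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{thm_intro_1}]
Let $\eta_1$ and $c_1$ be as in Proposition \ref{prop_rank}, and put
\[ \eta=\min\Big(\eta_1,\ \frac{\lambda}{2n^2},\ \frac{c_1}{12n}\Big). \]
Let $c$ be the constant attached to $\eta$ by Proposition \ref{prop_independence}. Decrease it so that $c\le\min(c_1,1/n)$ and $c^{-1/n}\ge\max(d_0,1/\eta)$. It still depends only on $n$. If $c\,d_1\cdots d_r<1$, then the set to be counted is empty. Otherwise $d=d_r$ is at least $d_0$, and $\delta=\lfloor\eta d\rfloor$ is at least $1$.

Call $f\in\cF_\cL$ \emph{general} if $f\in\Omega$ and $\Tay f_r\in U_d$. These are non-empty open conditions on the coefficients of $\Tay f_1,\dots,\Tay f_r$, defined over $k=\overline\bbF_q$. Choose a non-zero polynomial over $k$ which vanishes wherever they fail, and take the product of its conjugates over $\bbF_q$. Applying Lemma \ref{lem_taylor} to this product, we see that the proportion of $f\in\cF_\cL$ which are not general is $O(q^{-h/n})$.

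Let $\mathcal P$ be the set of separable closed points of $\bbP^n_K$ of degree at most $c\,d_1\cdots d_r$ which lie on $X_f$ for at least one general $f\in\cF_\cL$. If $f$ is general and $\mu(X_f)\le c\,d_1\cdots d_r$, then $f_r$ vanishes on some $\Gamma\in\mathcal P$.

By Proposition \ref{prop_independence}, every $\Gamma\in\mathcal P$ is $\delta$-independent. By Lemma \ref{lem_count}, the number of $\Gamma\in\mathcal P$ of degree $e$ and height $m$ is $O(q^{6n\delta m})$. By Proposition \ref{prop_rank}, each of them lies on $\{f_r=0\}$ for a proportion at most $q^{-c_1(dm+eh)}$ of all $f\in\cF_\cL$. Since $6n\delta\le c_1d/2$, the proportion of $f\in\cF_\cL$ with $\mu(X_f)\le c\,d_1\cdots d_r$ is
\[ O\Big(q^{-h/n}+\sum_{1\le e\le c\,d_1\cdots d_r}\ \sum_{m\ge0}q^{-c_1dm/2-c_1eh}\Big)=O\big(q^{-h/n}+q^{-c_1h}\big)=O(q^{-ch}). \qedhere \]
\end{proof}

\end{document}
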